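\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Cub}{\mathcal{C}}
\newcommand{\Spl}{\mathcal{S}}
\newcommand{\R}{\mathcal{R}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\PGL}{PGL}
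\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\title{The unirationality of the moduli space of curves of genus $15$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space $\M_{15}$ of smooth curves of genus $15$ is unirational, strengthening Bruno and Verra's theorem that it is rationally connected. More precisely, we show that the Hilbert scheme of curves of degree $16$ and genus $15$ in $\pp^4$ with general moduli is unirational over $\qq$. The parametrization starts from a rational normal quartic and three pairs of incident lines, and takes place in the derived category of the unique cubic threefold containing them.
\end{abstract}
\maketitle

\section{Introduction}
One of the oldest questions about the moduli space $\M_g$ asks for which $g$ it is unirational, that is, for which $g$ the general curve of genus $g$ can be written down in terms of free parameters. The space $\M_g$ has been shown to be
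\begin{itemize}
\item unirational for $g \leq 10$ (Severi \cite{Severi}),
\item unirational for $11 \leq g \leq 14$ (Sernesi \cite{Sernesi}, Chang--Ran \cite{CR1}, Verra \cite{Verra}),
\item of negative Kodaira dimension, and in fact rationally connected, for $g = 15$ (Chang--Ran \cite{CR2}, Bruno--Verra \cite{BV}),
\item of general type for $g \geq 22$ (Harris--Mumford \cite{HM}, Eisenbud--Harris \cite{EH1}, Farkas--Jensen--Payne \cite{FJP}).
\end{itemize}
Rational connectedness does not supply a parametrization. To our knowledge, genus $15$ has been the first open case of the unirationality problem since Verra's work in 2005. We settle this case here.

The standard way to prove unirationality is to present a moduli space as a tower of bundles over a space of simple configurations that impose independent conditions on a linear system. In genus $14$, Verra reaches such configurations by liaison. In genus $15$, the closest earlier work is that of Schreyer \cite{Schreyer}. He embeds the general curve in $\pp^4$ with degree $16$, shows that it lies on a unique cubic threefold, and recovers the curve from a matrix factorization of the cubic. He then builds matrix factorizations from line bundles on auxiliary curves. This proves that the space of such embedded curves is uniruled, but the unirational families obtained in this way do not dominate $\M_{15}$.

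\subsection{Statement of results}
Our main theorem is the following.

\begin{thm}\label{main}
The moduli space $\M_{15}$ is unirational.
\end{thm}

We deduce it from a statement about embedded curves. Let $\H$ be the open subscheme of the Hilbert scheme of $\pp^4$ parametrizing smooth, connected, nondegenerate, linearly normal curves $C$ of degree $16$ and genus $15$ such that
\begin{enumerate}[label=(H.\arabic*)]
\item\label{H1} the Petri map $H^0(\O_C(1)) \otimes H^0(\omega_C(-1)) \to H^0(\omega_C)$ is an isomorphism, and
\item\label{H2} $C$ lies on exactly one cubic threefold $Y_C$, and $Y_C$ is smooth.
\end{enumerate}
It is irreducible and dominates $\M_{15}$ (see Theorem \ref{schreyer}). Let $B$ be the variety of tuples
\[ (R,\ (\ell_3, m_3),\ (\ell_4, m_4),\ (\ell_5, m_5)), \]
where $R \subset \pp^4$ is a rational normal quartic and each $(\ell_r, m_r)$ is an ordered pair of distinct incident lines. The reason for the indexing appears below. Each of the four factors of $B$ is the $\PGL_5$-orbit of a rational point, so $B$ is unirational over $\qq$. Its dimension is $21 + 3 \cdot 10 = 51$.

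\begin{thm}\label{param}
There is a dominant rational map $B \times \mathbb{A}^{21} \dashrightarrow \H$ defined over $\qq$. In particular, $\H$ is unirational over $\qq$.
\end{thm}

\begin{cor}
The curves of genus $15$ defined over $\qq$ are Zariski dense in $\M_{15}$.
\end{cor}

\begin{rem}
The quotient $\H/\PGL_5$ is birational to the main component of the space of genus $15$ curves with a $g^4_{16}$. On the basis of his examples, Schreyer conjectured in \cite{Schreyer} that the maximal rationally connected fibration of this space has a three-dimensional base. Theorem \ref{param} shows that the base is a point.
\end{rem}

We use Schreyer's model, but we regard matrix factorizations as objects of the Kuznetsov component of the cubic $Y$. There is a sequence of irreducible moduli spaces $\sM_r$ of stable objects in this category, with $\dim \sM_r = r^2 + r + 2$. We show that rational normal quartics on $Y$ dominate $\sM_2$, and that curves of degree $16$ and genus $15$ give an open subset of $\sM_5$. We then pass from $\sM_{r-1}$ to $\sM_r$ by taking two extensions, each with an object attached to a line.

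Going from $\sM_2$ to $\sM_5$ thus requires a quartic and six lines. If these were all disjoint, they would impose $13 + 6\cdot 4 = 37$ conditions on the $35$-dimensional space of cubic forms, which is too many. The key point is that each step has one parameter to spare, and we can spend it on making the two lines meet. The count then drops to $13 + 3 \cdot 7 = 34$. We may therefore choose the configuration freely in $\pp^4$ and let it determine the cubic.

\begin{rem}
Comparing moduli spaces by means of extensions is a familiar technique for vector bundles on curves; see for example \cite{KS}. For cubic threefolds, it is used by Li--Lin--Pertusi--Zhao \cite{LLPZ} in their study of the irreducibility of these moduli spaces and of the fibers of their Abel--Jacobi maps. Our proof uses no new computer calculations, though the result we quote from \cite{Schreyer} was established with Macaulay2.
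\end{rem}

\subsection{Structure of the paper}
In Section \ref{kusec}, we recall the facts we need about cubic threefolds and prove two general results on families of objects in the Kuznetsov component. In Section \ref{curvesec}, we attach stable objects to rational quartics and to curves of genus $15$. The passage from $\sM_{r-1}$ to $\sM_r$ is carried out in Section \ref{extsec}. In Section \ref{paramsec}, we show that our configurations impose independent conditions on cubics, and we prove Theorems \ref{main} and \ref{param}.

\subsection{Notations and Conventions}
We work over $\cc$, and return to the field of definition at the end of the proof. We write $\Cub \subset \pp^{34}$ for the space of smooth cubic threefolds in $\pp^4$, and $Y$ always denotes a member of $\Cub$. For a curve $C \subset Y$, we write $I_C$ for its ideal sheaf in $Y$. A family of objects is a perfect complex on the total space of a family of cubics, and its members are the derived restrictions to the fibers. An extension of $A''$ by $A'$ is the middle term of an exact triangle $A' \to E \to A''$.

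\section{Cubic threefolds and their Kuznetsov components}\label{kusec}

\subsection{Lines}
Let $F$ be the Fano surface of lines on $Y$. It is smooth and irreducible, and the lines cover $Y$. The lines meeting a given line form a curve in $F$, which is irreducible when the given line is general \cite{CG}. Define
\[ D := \{ (\ell, m) \in F \times F : \ell \neq m \text{ and } \ell \cap m \neq \varnothing \}. \]
Incidence is one condition on a pair of curves in a smooth threefold, so the facts above show that $D$ is irreducible of dimension $3$.

\begin{lem}\label{meet}
Let $\Delta \subset F$ be a locally closed curve. A general line of $Y$ meets some line parametrized by $\Delta$.
\end{lem}
\begin{proof}
The lines in $\overline{\Delta}$ sweep out a surface in $Y$. This surface is ample, so it meets every line. A general line misses the finitely many lines in $\overline{\Delta} \smallsetminus \Delta$.
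\end{proof}

\subsection{The rotation functor}
The Kuznetsov component of $Y$ is
\[ \Ku(Y) := \{ E \in D^b(Y) : R\Gamma(E) = R\Gamma(E(-1)) = 0 \}. \]
Let $L_A(E)$ denote the cone of the evaluation map $\RHom(A, E) \otimes A \to E$. The functor $\pr := L_{\O} L_{\O(1)}$ is left adjoint to the inclusion $\Ku(Y) \subset D^b(Y)$. Since $\omega_Y = \O(-2)$, the functor $\mathbb{D}(E) := E^\vee(-1)$ is an anti-autoequivalence of $\Ku(Y)$.

By \cite{Kuz}, the functor $\mathsf{O}(E) := L_{\O}(E(1))$ is an autoequivalence of $\Ku(Y)$ with $\mathsf{O}^3 \cong [2]$, and the Serre functor of $\Ku(Y)$ is $\mathsf{O}[1]$. We set $\Phi := \mathsf{O}^2[-1]$. Then $\Phi^3 \cong [1]$ and $\Phi^{-1} \cong \mathsf{O}[-1]$, and Serre duality reads
\begin{equation}\label{serre}
\Hom(A, A')^\vee \cong \Hom(A', \Phi^5 A).
\end{equation}
The formulas defining $\pr$, $\mathbb{D}$ and $\Phi^{\pm 1}$ make sense for any family of smooth cubics, and they commute with base change.

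To a line $\ell \subset Y$ we attach three objects of $\Ku(Y)$:
\[ K_\ell := \Phi^{-1} I_\ell = \ker(\O^{\oplus 3} \to I_\ell(1)), \qquad I_\ell, \qquad J_\ell := \Phi I_\ell. \]
The numerical Grothendieck group of $\Ku(Y)$ is free of rank $2$ \cite{BMMS}, with basis $a := [I_\ell]$ and $b := [J_\ell]$. We have $[K_\ell] = a - b$, and the Euler form is given by
\begin{equation}\label{euler}
\chi(a,a) = \chi(b,b) = \chi(b,a) = -1, \qquad \chi(a,b) = 0.
\end{equation}
The sheaves $I_\ell$ and $K_\ell$ have $(\mathrm{rank}, c_1) = (1,0)$ and $(2,-1)$, so a class is determined by its rank and first Chern class. In particular, for $E \in \Ku(Y)$,
\begin{equation}\label{class}
(\mathrm{rank}\, E, c_1(E)) = (2r+1, -r) \quad \Longrightarrow \quad [\Phi E] = ra + b.
\end{equation}

\begin{lem}\label{disjoint}
If $m$ and $n$ are disjoint lines, then $\RHom(I_m, J_n) = 0$.
\end{lem}
\begin{proof}
Since $I_n \in \Ku(Y)$, we have
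\[ \RHom(I_m, J_n) = \RHom(K_m, I_n) = \RHom(I_m(1), I_n)[1] = \RHom(\O_m(1), I_n)[2]. \]
Near $m$, the sheaf $I_n$ agrees with $\O_Y$. By Serre duality on $Y$, the last complex is therefore dual to a shift of $R\Gamma(\O_m(-1)) = 0$.
\end{proof}

\subsection{Stability}
We collect the results we need about stability in one statement.

\begin{thm}[\cite{BMMS, BLMS, PY, BLMNPS, LLPZ}]\label{stab}
There is a Bridgeland stability condition on $\Ku(Y)$ with the following properties.
\begin{enumerate}
\item The central charge is given by $Z(a) = 1$ and $Z(b) = e^{i\pi/3}$. Each $I_\ell$ is stable of phase $0$. The functor $\Phi$ preserves stability and semistability, and it raises phases by $1/3$.
\item Stability and semistability are open conditions in families of objects on $Y$. The semistable objects of a given class and phase form an algebraic stack of finite type, and the stable ones have a moduli space.
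\item For primitive $v$, the moduli space of stable objects of class $v$ and fixed phase is smooth and irreducible of dimension $1 - \chi(v,v)$.
\end{enumerate}
\end{thm}

The stability condition is constructed in \cite{BMMS, BLMS}. Pertusi and Yang \cite{PY} show that the $I_\ell$ are stable and that the Serre functor acts on the stability condition through $\widetilde{\GL}{}_2^+(\mathbb{R})$. Because $\Phi^3 \cong [1]$, the element corresponding to $\Phi$ is conjugate to translation of phases by $1/3$. Moving within the $\widetilde{\GL}{}_2^+(\mathbb{R})$-orbit then gives the normalization in (1). Part (2) is in \cite{BLMNPS}. In part (3), smoothness is in \cite{PY} and irreducibility is in \cite{LLPZ}.

Let $A$ and $A'$ be semistable of phases $\phi$ and $\phi'$. By \eqref{serre},
\begin{equation}\label{range}
\Ext^i(A, A') \neq 0 \quad \Longrightarrow \quad 0 \leq \phi' - \phi + i \leq 5/3.
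\end{equation}
In these terms, \eqref{euler} becomes
\begin{equation}\label{sine}
\chi(A, A') = \tfrac{2}{\sqrt{3}}\, |Z(A)|\, |Z(A')| \sin\left(\pi(\phi' - \phi - \tfrac13)\right).
\end{equation}
By \eqref{range}, a semistable object has self-extensions only in degrees $0$ and $1$. Hence the stack of semistable objects of class $v$ is smooth of dimension $-\chi(v,v)$.

\begin{definition}
For $r \geq 1$, let $\sM_r$ be the moduli space of stable objects of class $ra + b$ with phase in $(0, 1/3)$. Let $\sN_r$ be the moduli space of stable objects of class $ra$ and phase $0$.
\end{definition}

Both spaces are smooth, with $\dim \sM_r = r^2 + r + 2$ and $\dim \sN_r = r^2 + 1$, and $\sM_r$ is irreducible. Universal families exist \'etale locally. Our arguments on these spaces concern only smoothness and dominance, so we use universal families without further comment.

\subsection{Complete families}
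A family of objects $E_w \in \Ku(Y)$ over a smooth variety $W$ is \emph{complete} if the Kodaira--Spencer map $T_wW \to \Ext^1(E_w, E_w)$ is surjective for every $w$. For a complete family of semistable objects, the map to the moduli stack is smooth, hence open.

\begin{lem}\label{extlem}
Let $\{A_s\}$ and $\{A'_t\}$ be complete families. Consider an open set of pairs $(s,t)$ on which $\Ext^1(A_s, A'_t) = 0$ and $\RHom(A'_t, A_s)$ is concentrated in degree $1$. Over this set, the spaces $\Ext^1(A'_t, A_s)$ form a vector bundle, and the tautological family of extensions over its total space is complete.
\end{lem}
\begin{proof}
The first claim is cohomology and base change. Let $A \xrightarrow{j} E \to A'$ be one of the extensions, and let $\epsilon \in \Ext^1(E,E)$. Since $\Ext^1(A, A') = 0$, there exists $\alpha \in \Ext^1(A,A)$ with $\epsilon \circ j = j[1] \circ \alpha$. This says that $j$ lifts to a map $A_\alpha \to E_\epsilon$ of first-order deformations. The cone of the lift is a first-order deformation of $A'$. Thus $E_\epsilon$ is an extension of a deformation of $A'$ by a deformation of $A$. By completeness and base change, it comes from a tangent vector to the total space.
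\end{proof}

The next result lets us prove stability without examining subobjects. The first half of its proof adapts the argument of Dr\'ezet and Le Potier \cite{DLP} on deformations of Harder--Narasimhan filtrations. We allow the cubic to vary.

\begin{prop}\label{genstable}
Let $W$ be a smooth irreducible variety with a map $y: W \to \Cub$ and a family of objects $E_w \in \Ku(Y_{y(w)})$. Suppose that, for all $w$, we have $\Hom(E_w, E_w) = \cc$ and the Kodaira--Spencer map $\ker(dy_w) \to \Ext^1(E_w, E_w)$ is surjective. Then $E_w$ is semistable for very general $w$.
\end{prop}
\begin{proof}
Choose a countable algebraically closed field $k \subset \cc$ over which the family is defined, and let $w$ be generic over $k$. Write the Harder--Narasimhan factors of $E := E_w$ as $A_1, \ldots, A_n$, with phases $\phi_1 > \cdots > \phi_n$. Let $E_{\leq i} \to E \to E_{>i}$ be the associated triangles. Suppose for contradiction that $n \geq 2$.

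We first claim that
\begin{equation}\label{consec}
\Ext^1(A_i, A_{i+1}) = 0 \quad \text{for all } i.
\end{equation}
Represent the filtration by a bounded complex of vector bundles, filtered by subcomplexes of subbundles. Then $\RHom(E,E)$ has an increasing filtration $G_\bullet$ with
\[ G_p/G_{p-1} = \bigoplus_i \RHom(A_i, A_{i+p}), \]
where $G_0$ consists of the maps preserving the filtration. Set $Q := \RHom(E,E)/G_0$. By \eqref{range}, we have $H^2(G_0) = 0$, so $\Ext^1(E,E) \to H^1(Q)$ is surjective.

The filtered complex is defined over a finitely generated extension of $k(W)$. It therefore spreads out over a variety that is smooth over $W$ at a point above $w$. Hence the filtration extends along every tangent vector at $w$. By our hypothesis on the Kodaira--Spencer map, $\Ext^1(E,E) \to H^1(Q)$ is zero, and so $H^1(Q) = 0$. The graded pieces of $Q$ have no cohomology in degrees $\leq 0$, so $H^1(G_1/G_0)$ injects into $H^1(Q)$. This proves \eqref{consec}.

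Now put $\delta_i := \phi_i - \phi_{i+1}$. If $\delta_i < 2/3$, then $\RHom(A_i, A_{i+1})$ lives in degrees $1$ and $2$ by \eqref{range}, and it has negative Euler characteristic by \eqref{sine}. This contradicts \eqref{consec}. If $\delta_i > 2/3$, then $\Ext^1(E_{>i}, E_{\leq i}) = 0$ by \eqref{range}. In this case $E$ is decomposable, contradicting $\Hom(E,E) = \cc$. Hence $\delta_i = 2/3$ for all $i$.

It follows that $\RHom(A_2, A_1)$ lives in degrees $0$ and $1$ and has positive Euler characteristic. So there is a nonzero map $A_2 \to A_1$. It extends to $E_{>1}$, because $\Ext^1(E_{>2}, A_1) = 0$ by \eqref{range}. Consider the endomorphism
\[ E \to E_{>1} \to A_1 \to E, \]
whose square is zero. Its restriction to $E_{\leq 2}$ is nonzero, because both maps in
\[ \Hom(A_2, A_1) \to \Hom(E_{\leq 2}, A_1) \to \Hom(E_{\leq 2}, E) \]
are injective. Indeed, their kernels are quotients of $\Ext^{-1}(A_1, A_1)$ and $\Ext^{-1}(E_{\leq 2}, E_{>1})$, which vanish by \eqref{range}. We have again contradicted $\Hom(E,E) = \cc$.
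\end{proof}

\section{From curves to stable objects}\label{curvesec}
Let $C \subset Y$ be a smooth curve. The local $\Ext$ sheaves from $I_C$ to itself are $\O_Y$ in degree $0$ and $N_{C/Y}$ in degree $1$, and the others vanish. Since $\O_Y$ has no higher cohomology, we obtain
\begin{equation}\label{ideal}
\Hom(I_C, I_C) = \cc, \qquad \Ext^{i+1}(I_C, I_C) = H^i(N_{C/Y}) \quad (i \geq 0).
\end{equation}
For $i = 0$, this identification is the Kodaira--Spencer map of the universal ideal sheaf on the Hilbert scheme. For the two kinds of curves we care about, projecting a suitable twist of $I_C$ to $\Ku(Y)$ will leave these groups unchanged.

\subsection{Rational normal quartics}
Let $\R(Y)$ be the Hilbert scheme of rational normal quartics $R \subset Y$ with $H^1(N_{R/Y}) = 0$. It is smooth of dimension $8$. For $R \in \R(Y)$, define
\[ E_R := \Phi\big(\pr(I_R(2))[-1]\big). \]

\begin{prop}\label{quartic}
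On each irreducible component of $\R(Y)$, a suitable shift of the family $E_R$ defines a dominant rational map to $\sM_2$.
\end{prop}
\begin{proof}
We have $R\Gamma(I_R(1)) = 0$ and $R\Gamma(I_R(2)) = \cc^6$, so there is a triangle
\[ \O^{\oplus 6} \to I_R(2) \to \pr(I_R(2)). \]
Thus $\pr(I_R(2))[-1]$ has rank $5$ and $c_1 = -2$. By \eqref{class}, we have $[E_R] = 2a + b$.

By Serre duality, $\RHom(I_R(2), \O)$ is dual to a shift of $R\Gamma(I_R) = 0$. Using adjunction and the triangle, we see that the natural map $\RHom(I_R, I_R) \to \RHom(E_R, E_R)$ is an isomorphism. By \eqref{ideal}, the family $E_R$ is complete and its members have only scalar endomorphisms. Proposition \ref{genstable} shows that the very general member is semistable. It is then stable, as its class is primitive. Completeness and the irreducibility of $\sM_2$ give dominance.
\end{proof}

\subsection{Curves of genus $15$}
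The Brill--Noether number of a $g^4_{16}$ in genus $15$ is zero. We need the following known result.

\begin{thm}[\cite{Gieseker, EH2, Schreyer}]\label{schreyer}
The scheme $\H$ is smooth and irreducible of dimension $66$, and it dominates $\M_{15}$.
\end{thm}

In more detail, condition \ref{H1} implies that the Hilbert scheme is smooth over $\M_{15}$ at $C$, of relative dimension $24$. It holds on the general curve by the Gieseker--Petri theorem \cite{Gieseker}. Only one component of the space of curves with a $g^4_{16}$ dominates $\M_{15}$, by \cite{EH2}. Finally, Schreyer \cite{Schreyer} shows that the general member of this component is embedded in $\pp^4$ and satisfies \ref{H2}.

For $C \in \H$, we work on $Y = Y_C$ and define
\[ E_C := \Phi\, \mathbb{D}\big(\pr(I_C(3))[-1]\big). \]

\begin{lem}\label{petri}
We have $[E_C] = 5a + b$. If $C, C' \in \H$ lie on the same cubic, then the natural map
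\[ \RHom(I_C, I_{C'}) \to \RHom(E_{C'}, E_C) \]
is an isomorphism.
\end{lem}
\begin{proof}
The line bundles $\O_C(2)$ and $\O_C(3)$ are nonspecial, with $18$ and $34$ sections respectively. Meanwhile, $h^0(\O_Y(2)) = 15$ and $h^0(\O_Y(3)) = 34$. Both restriction maps are injective by \ref{H2}. Hence
\[ R\Gamma(I_C(2)) = \cc^3[-1] \qquad \text{and} \qquad R\Gamma(I_C(3)) = 0. \]
Set $\Omega := \Omega^1_{\pp^4}(1)|_Y$, so that $L_{\O}(\O(1)) = \Omega[1]$ by the Euler sequence. Applying $L_\O$ to the triangle $\O(1)^{\oplus 3}[-1] \to I_C(3) \to L_{\O(1)}(I_C(3))$ gives
\begin{equation}\label{tri}
\Omega^{\oplus 3} \to I_C(3) \to \pr(I_C(3)).
\end{equation}
Thus $\pr(I_C(3))[-1]$ has rank $11$ and $c_1 = -6$. Its image under $\mathbb{D}$ has rank $11$ and $c_1 = -5$, so $[E_C] = 5a + b$ by \eqref{class}.

For the second claim, use adjunction and the triangle \eqref{tri} for $C'$. We see that it suffices to prove $\RHom(I_C(3), \Omega) = 0$. By Serre duality, this is equivalent to $R\Gamma(I_C(1) \otimes \Omega^\vee) = 0$. The Euler sequence identifies the latter complex with the cone of
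\[ R\Gamma(I_C) \to H^0(\O_Y(1))^\vee \otimes R\Gamma(I_C(1)). \]
Since $C$ is connected, nondegenerate and linearly normal, both sides are concentrated in degree $2$. In that degree, the map is
\[ H^1(\O_C) \to H^0(\O_C(1))^\vee \otimes H^1(\O_C(1)). \]
This is the dual of the Petri map, so it is an isomorphism by \ref{H1}.
\end{proof}

Let $\Spl \to \Cub$ be the relative moduli space of perfect complexes on smooth cubics that have only scalar endomorphisms and no negative self-extensions. It is an algebraic space, locally of finite type, and defined over $\qq$ \cite{Inaba, Lieblich}. Its relative tangent space at $E$ is $\Ext^1(E,E)$, and it is smooth over $\Cub$ wherever $\Ext^2(E,E) = 0$. Each $\sM_r$ is open in the fiber over $Y$.

\begin{prop}\label{open}
There is a dense open subset $\H^\circ \subset \H$, defined over $\qq$ and smooth over $\Cub$, on which $C \mapsto E_C$ is an open immersion into $\Spl$. For very general $C \in \H$, a shift of $E_C$ lies in the space $\sM_5$ of the cubic $Y_C$.
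\end{prop}
\begin{proof}
The relative tangent space of $\H \to \Cub$ at $C$ is $H^0(N_{C/Y})$. By \eqref{ideal} and Lemma \ref{petri}, it maps isomorphically to $\Ext^1(E_C, E_C)$, and $\Hom(E_C, E_C) = \cc$. By Proposition \ref{genstable}, the object $E_C$ is semistable for very general $C$. Its class $5a + b$ is primitive, which proves the last claim.

For such $C$, we have $H^1(N_{C/Y}) = \Ext^2(E_C, E_C) = 0$. Let $\H^\circ$ be the open subset where this vanishing holds. Then $\H^\circ$ is smooth over $\Cub$, and so is $\Spl$ along its image. The map $\H^\circ \to \Spl$ is an isomorphism on relative tangent spaces, so it is \'etale. It is also injective. Indeed, if $E_C \cong E_{C'}$ on the same cubic, then Lemma \ref{petri} gives a nonzero map $I_C \to I_{C'}$, which forces $C' = C$.
\end{proof}

\section{Extensions by incident lines}\label{extsec}
Fix a smooth cubic $Y$. The goal of this section is to build the general object of $\sM_r$ from an object of $\sM_{r-1}$ and a point of $D$. On the level of classes, the two steps are
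\[ (r-1)a + b \ \xrightarrow{\ +[K_m]\ }\ ra \ \xrightarrow{\ +[J_\ell]\ }\ ra + b. \]
Recall that $K_m$ and $J_\ell$ are stable, of phases $-1/3$ and $1/3$.

\subsection{Stability of extensions}
Note that a stable object with phase in $(0,1)$ has class $sa + tb$ with $t \geq 1$.

\begin{lem}\label{stableext}
Let $U$ be stable of phase $0$. Let $G$ be stable, with phase in $(0,1)$ and class of the form $sa + b$. Then every nonsplit extension $U \to E \to G$ is stable.
\end{lem}
\begin{proof}
The stable factors of $E$ have phases in $[0,1)$. If the phase $0$ occurs, there is a nonzero map $E \to U'$ with $U'$ stable of phase $0$. Since $\Hom(G, U') = 0$, the composite $U \to U'$ is nonzero. It is therefore an isomorphism, and the extension splits. So all stable factors have phase in $(0,1)$. Each contributes at least $1$ to the coefficient of $b$ in $[E]$, so there is only one.
\end{proof}

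\begin{lem}\label{ssext}
Let $r \geq 2$ and $E \in \sM_{r-1}$. Every nonsplit extension $K_m \to U \to E$ is semistable of phase $0$.
\end{lem}
\begin{proof}
Let $\phi$ be the phase of $E$. The Harder--Narasimhan factors of $U$ have phases in $[-1/3, \phi]$, and $[U] = ra$. If $U$ is not semistable, the factors of positive phase form a nonzero object $U_+$. Its class $sa + tb$ satisfies $t \geq 1$ and $s \geq (r-1)t$.

The remaining factors have phases in $[-1/3, 0]$ and total class $(r-s)a - tb$, so $r - s \geq t$. Adding these inequalities gives $r \geq rt$. Hence $t = 1$ and $s = r-1$. Now $[U_+] = [E]$ is primitive and no factor of $U_+$ has phase above $\phi$, so $U_+$ is stable of phase $\phi$. Since $\Hom(U_+, K_m) = 0$, the map $U_+ \to E$ is nonzero. It is therefore an isomorphism, and the extension splits.
\end{proof}

\subsection{Objects of class $ra$}
The spaces $\sN_r$ are closely related to moduli spaces of Ulrich bundles on $Y$, which are studied in \cite{LMS, FP}. We prove the facts we need directly.

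\begin{lem}\label{dense}
The space $\sN_r$ is nonempty, and stable objects are dense in the stack of semistable objects of class $ra$ and phase $0$.
\end{lem}
\begin{proof}
The stack contains $I_\ell^{\oplus r}$ and is smooth of dimension $r^2$. A strictly semistable object is an extension of semistable objects of phase $0$, of classes $ka$ and $(r-k)a$ with $0 < k < r$. By \eqref{range}, the $\Ext$ groups between two such objects live in degrees $0$ and $1$. The stack of these extensions therefore has dimension
\[ k^2 + (r-k)^2 + k(r-k) < r^2. \qedhere \]
\end{proof}

Let $U \in \sN_r$. By \eqref{range} and \eqref{euler}, the complex $\RHom(K_m, U)$ lives in degrees $0$ and $1$ and has Euler characteristic zero. Locally on $\sN_r \times F$, it is thus computed by a square matrix $\theta$. Define
\[ \Theta_r := \{ (U, m) \in \sN_r \times F : \Hom(K_m, U) \neq 0 \}, \]
which is locally the zero locus of $\det \theta$. Let $P_r \to \Theta_r$ be the space of triples $(U, m, [f])$ with $[f] \in \pp\Hom(K_m, U)$. If $\theta$ has size $e$, then $P_r$ is locally cut out in $\sN_r \times F \times \pp^{e-1}$ by the $e$ equations $\theta f = 0$.

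\begin{lem}\label{theta}
Let $r \geq 2$. Then $P_r$ is smooth of dimension $r^2 + 2$, and each of its components maps onto a divisor in $\sN_r \times F$. For $(U, \ell) \notin \Theta_r$, we have
\[ \RHom(K_\ell, U) = \RHom(U, J_\ell) = 0. \]
\end{lem}
\begin{proof}
Let $(U, m, [f]) \in P_r$ and let $E$ be the cone of $f$. By Lemma \ref{stableext} with $G = K_m[1]$, we have $E \in \sM_{r-1}$. The phase of $E$ is less than $1/3$, so $\Ext^2(E, U) = 0$ by \eqref{range}. Hence composition with $f$ is a surjection
\[ \Ext^1(U,U) \to \Ext^1(K_m, U). \]
Up to sign, this map is the derivative of $\theta f$ along $\sN_r$, taken modulo the image of $\theta$. Therefore the equations $\theta f = 0$ have independent differentials, and $P_r$ is smooth of dimension $\dim \sN_r + 1 = r^2 + 2$.

It follows that $\Theta_r$ is nowhere dense, so it has pure codimension $1$. The map $P_r \to \Theta_r$ is proper and surjective with connected fibers. Each irreducible component of the smooth space $P_r$ is a connected component, so it maps onto a connected component of $\Theta_r$, which is a divisor. Finally, \eqref{serre} gives $\Ext^i(U, J_\ell)^\vee \cong \Ext^{1-i}(K_\ell, U)$, which proves the last claim.
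\end{proof}

\subsection{Dominating $\sM_r$}
We treat the second of the two extensions first.

\begin{prop}\label{second}
Let $r \geq 2$, let $U \in \sN_r$ and let $\ell \in F$. Then $\RHom(J_\ell, U) \cong \cc^r[-1]$, and every nonsplit extension $U \to E' \to J_\ell$ lies in $\sM_r$. As $(U, \ell)$ ranges over any component of $\sN_r \times F$, these extensions dominate $\sM_r$.
\end{prop}
\begin{proof}
By \eqref{range}, the complex $\RHom(J_\ell, U)$ lives in degrees $1$ and $2$. By \eqref{serre}, its cohomology in degree $2$ is dual to $\Hom(U, I_\ell)$. This vanishes, since $U$ and $I_\ell$ are nonisomorphic stable objects of the same phase. As $\chi(b, ra) = -r$, the first claim follows. Stability is Lemma \ref{stableext}.

Off $\Theta_r$, we have $\Ext^1(U, J_\ell) = 0$ by Lemma \ref{theta}. There the family of extensions is complete by Lemma \ref{extlem}, so it dominates the irreducible space $\sM_r$.
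\end{proof}

\begin{prop}\label{first}
Let $r \geq 3$. For general $(E, m) \in \sM_{r-1} \times F$, we have $\RHom(E, K_m) \cong \cc^{r-1}[-1]$, and the general extension $K_m \to U \to E$ lies in $\sN_r$. The resulting pairs $(U, m)$ are dense in an irreducible divisor of $\sN_r \times F$ that dominates a component of $\sN_r$.
\end{prop}
\begin{proof}
By Proposition \ref{second}, a general $E$ fits in a triangle $U' \to E \to J_n$, where $U'$ is general in a component of $\sN_{r-1}$. Take $m$ disjoint from $n$ with $(U', m) \notin \Theta_{r-1}$. We claim that
\begin{equation}\label{two}
\Ext^2(E, K_m) = 0 \qquad \text{and} \qquad \Ext^1(K_m, E) = 0.
\end{equation}
The first group is dual to $\Hom(I_m, E)$. It vanishes because $\Hom(I_m, U') = 0$ by stability and $\Hom(I_m, J_n) = 0$ by Lemma \ref{disjoint}. For the second, we have $\Ext^1(K_m, U') = 0$ by Lemma \ref{theta}, while $\Ext^1(K_m, J_n)$ is dual to $\Hom(J_n, J_m) = 0$.

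By \eqref{range}, the complex $\RHom(E, K_m)$ lives in degrees $1$ and $2$. Its Euler characteristic is $-(r-1)$, so \eqref{two} gives the first assertion.

The objects $K_m$ form a complete family over $F$, by \eqref{ideal}. By \eqref{two} and Lemmas \ref{extlem} and \ref{ssext}, the nonsplit extensions $U$ then form a complete family of semistable objects. This family is irreducible. By Lemma \ref{dense}, its general member is stable, and it dominates a component of $\sN_r$.

Each stable extension $K_m \xrightarrow{f} U \to E$ gives a point $(U, m, [f])$ of $P_r$. This point determines $E$, and it determines the extension class up to a scalar. The points so obtained therefore form a family of dimension
\[ \dim \sM_{r-1} + \dim F + (r-2) = (r^2 - r + 2) + 2 + (r-2) = r^2 + 2. \]
By Lemma \ref{theta}, this family is dense in a component of $P_r$, so its image in $\sN_r \times F$ is dense in a divisor.
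\end{proof}

Proposition \ref{first} says that a general $U$ in this component arises from a whole curve of lines $m$. This is the spare parameter mentioned in the introduction.

\begin{prop}\label{step}
Let $r \geq 3$. Choose general $E \in \sM_{r-1}$ and $(\ell, m) \in D$, and form general extensions
\[ K_m \to U \to E \qquad \text{and} \qquad U \to E' \to J_\ell. \]
Then $\RHom(E, K_m) \cong \cc^{r-1}[-1]$ and $\RHom(J_\ell, U) \cong \cc^r[-1]$, and the objects $E'$ dominate $\sM_r$.
\end{prop}
\begin{proof}
The data consisting of $E$, the pair $(\ell, m)$ and the first extension class form an irreducible space. Since $D$ dominates $F$, Proposition \ref{first} applies to its general point. Let $\sN$ be the component of $\sN_r$ found there. By Proposition \ref{second}, it suffices to show that the pairs $(U, \ell)$ dominate $\sN \times F$.

For general $U \in \sN$, the lines $m$ that give rise to $U$ include a locally closed curve $\Delta \subset F$. By Lemma \ref{meet}, a general line $\ell$ is incident to some $m \in \Delta$. Hence the general pair $(U, \ell)$ occurs.
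\end{proof}

\section{The parametrization}\label{paramsec}

\subsection{Cubics through a quartic and six lines}
Let $B^\circ \subset B$ be the open subset of configurations such that
\begin{enumerate}[label=(B.\arabic*)]
\item\label{B1} the four curves $R$ and $\ell_r \cup m_r$ $(r = 3,4,5)$ are pairwise disjoint,
\item\label{B2} their union lies on exactly one cubic $Y$, and $Y$ is smooth,
\item\label{B3} $H^1(N_{R/Y}) = 0$.
\end{enumerate}
Under \ref{B1}, the restriction of $\O(3)$ to the union has $34$ sections, so there is always at least one cubic. We will show that $B^\circ$ is nonempty by specializing $R$ into a hyperplane, as in Hirschowitz's m\'ethode d'Horace \cite{Hirschowitz}. We begin with the lines.

\begin{lem}\label{quadrics}
Three general pairs of incident lines in $\pp^4$ lie on no quadric, and they lie on a smooth cubic.
\end{lem}
\begin{proof}
In a suitable basis $e_1, e_2, e_3, f_1, f_2$, three general planes are
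\[ \Pi_1 = \langle e_2, e_3, f_1 \rangle, \qquad \Pi_2 = \langle e_1, e_3, f_2 \rangle, \qquad \Pi_3 = \langle e_1, e_2, f_1 + f_2 \rangle. \]
Let $q_i$ be a general product of two linear forms on $\Pi_i$. Let $\Gamma$ be the union of the three disjoint conics $\{q_i = 0\}$. A quadric $q$ containing $\Gamma$ restricts to $c_i q_i$ on $\Pi_i$, for some constants $c_i$. Evaluating at $e_1, e_2, e_3$, we find
\[ c_2 q_2(e_1) = c_3 q_3(e_1), \qquad c_3 q_3(e_2) = c_1 q_1(e_2), \qquad c_1 q_1(e_3) = c_2 q_2(e_3). \]
The six values $q_i(e_j)$ are general, so $c_1 = c_2 = c_3 = 0$. Thus each $\Pi_i$ is isotropic for $q$. This puts $e_1, e_2, e_3$ in the kernel of $q$. Since $q$ also vanishes at $f_1$, $f_2$ and $f_1 + f_2$, we get $q = 0$.

Because $h^0(\O_\Gamma(2)) = 15 = h^0(\O_{\pp^4}(2))$, it follows that $H^1(I_{\Gamma/\pp^4}(2)) = 0$. We also have $H^1(\O_\Gamma(1)) = 0$. Hence $I_{\Gamma/\pp^4}$ is $3$-regular, and $I_{\Gamma/\pp^4}(3)$ is globally generated. By Bertini's theorem, a general cubic containing $\Gamma$ is smooth away from $\Gamma$. It is smooth along $\Gamma$ as well. Indeed, at smooth points of the curve $\Gamma$ the conormal space has dimension $3$, and at each of the three nodes $\Gamma$ has embedding dimension $2$.
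\end{proof}

\begin{lem}\label{pairs}
Let $S \subset Y$ be a smooth hyperplane section. Let $V$ be a space of sections of a line bundle on $S$, with $\dim V \geq 2$. For general $(\ell, m) \in D$, the points $\ell \cap S$ and $m \cap S$ impose two independent conditions on $V$.
\end{lem}
\begin{proof}
The map $F \dashrightarrow S$ sending $\ell$ to $\ell \cap S$ is dominant, because lines cover $Y$ and only finitely many lie in $S$. Composing with the map given by $V$, we obtain a nonconstant rational map $\psi$ on $F$. If the lemma fails, then $\psi(\ell) = \psi(m)$ for general $(\ell, m) \in D$.

Fix a general $\ell$, and let $\Delta$ be a sufficiently small dense open subset of the curve of lines meeting $\ell$. For each $m \in \Delta$, the map $\psi$ takes the value $\psi(m) = \psi(\ell)$ at the general line meeting $m$. By Lemma \ref{meet}, these lines are dense in $F$ as $m$ varies. So $\psi$ is constant, a contradiction.
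\end{proof}

\begin{prop}\label{interp}
The set $B^\circ$ is nonempty, and the map $B^\circ \to \Cub$ is dominant.
\end{prop}
\begin{proof}
Let $Y$ be a smooth cubic as in Lemma \ref{quadrics}. Since $D$ is irreducible, a general point of $D^3$ gives three disjoint pairs of lines on $Y$ that lie on no quadric.

Let $S = Y \cap H$ be a smooth hyperplane section. Write $S$ as the blowup of $\pp^2$ at six points, with line class $h$ and exceptional classes $\varepsilon_1, \ldots, \varepsilon_6$. Let $R_0 \subset S$ be a smooth rational curve of class $2h - \varepsilon_1 - \varepsilon_2$. It has degree $4$ and $R_0^2 = 2$. The class
\[ 3H - R_0 = 7h - 2\varepsilon_1 - 2\varepsilon_2 - 3(\varepsilon_3 + \cdots + \varepsilon_6) \]
is nonnegative on the $27$ lines, so it is nef. It has degree $5$ and self-intersection $5$, so $h^0(S, 3H - R_0) = 6$. Apply Lemma \ref{pairs} three times. For a general point of $D^3$, we find that no nonzero section of $3H - R_0$ vanishes at the six points where the lines meet $S$. The lines are also disjoint from $R_0$, and none lies in $H$.

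A section of $\O_Y(3)$ vanishing on $R_0$ and on the six lines must therefore vanish on $S$. Dividing by the equation of $H$ leaves a quadric containing the six lines, which is zero. Thus $Y$ is the only cubic containing the configuration.

The bundle $N_{R_0/Y}$ is an extension of $\O_{\pp^1}(4)$ by $\O_{\pp^1}(2)$. Hence $H^1(N_{R_0/Y}) = 0$, and $R_0$ moves in a family of dimension $8$ on $Y$. The nearby curves lying in a hyperplane form a family of dimension $4 + \dim |R_0| = 7$. So $R_0$ deforms on $Y$ to a rational normal quartic. Conditions \ref{B1}--\ref{B3} are open, so $B^\circ$ is nonempty.

The fiber of $B^\circ \to \Cub$ over $Y$ is open in $\R(Y) \times D^3$, which has dimension $8 + 9 = 17$. Since $51 - 17 = 34 = \dim \Cub$, the map is dominant.
\end{proof}

\subsection{A tower of vector bundles over $B^\circ$}
We now put the pieces together.

\begin{proof}[Proof of Theorem \ref{param}]
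By Proposition \ref{open}, the map $\H^\circ \to \Cub$ is dominant. Choose a very general $C_0 \in \H^\circ$ and set $Y = Y_{C_0}$. After shifting the family $E_C$, we may assume that $E_{C_0} \in \sM_5$. We use this family to identify $\H^\circ$ with an open subspace of $\Spl$. Then $\H^\circ \cap \sM_5$ is a dense open subset of $\sM_5$.

By Proposition \ref{interp} and generic smoothness, the fiber of $B^\circ \to \Cub$ over $Y$ is nonempty and the map is smooth along it. Fix a component of this fiber. It is a dense open subset of $\R_0 \times D^3$, for some component $\R_0$ of $\R(Y)$.

We construct irreducible varieties
\[ T_5 \to T_4 \to T_3 \to T_2 := B^\circ, \]
each carrying a family of objects on the corresponding cubics. On $T_2$, we take the family $E_R$, shifted as in Proposition \ref{quartic} so that $\R_0$ dominates $\sM_2$. Given $T_{r-1}$ with its family $E$, we proceed in two steps.
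\begin{enumerate}
\item Restrict to the open subset where $\RHom(E, K_{m_r})$ is concentrated in degree $1$. Pass to the total space of the vector bundle with fibers $\Ext^1(E, K_{m_r})$. It carries a tautological family of extensions $U$.
\item Restrict to the open subset where $\RHom(J_{\ell_r}, U)$ is concentrated in degree $1$. Let $T_r$ be the total space of the vector bundle with fibers $\Ext^1(J_{\ell_r}, U)$, with its tautological family of extensions.
\end{enumerate}
The family on $T_{r-1}$ does not involve the pair $(\ell_r, m_r)$ once the cubic is fixed. We may therefore apply Proposition \ref{step} inductively over our chosen component of the fiber. It shows that the open subsets above are nonempty, that the bundles have ranks $r-1$ and $r$, and that the part of $T_r$ over this component dominates $\sM_r$. The ranks add up to $5 + 7 + 9 = 21$, so $T_5$ is birational to $B \times \mathbb{A}^{21}$.

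The family on $T_5$ defines a rational map $\mu: T_5 \dashrightarrow \Spl$ over $\Cub$. Let $t$ be a general point of $T_5$ over our chosen component. Then $\mu$ is defined at $t$, and $\mu(t) \in \H^\circ \cap \sM_5$. The differential of $\mu$ at $t$ surjects onto the tangent space of $\sM_5$, and $T_5 \to \Cub$ is smooth at $t$. So $\mu$ is smooth at $t$. Hence $\mu^{-1}(\H^\circ)$ is a nonempty open subset of $T_5$ that dominates $\H^\circ$.

Finally, the spaces $B^\circ$, $\H^\circ$ and $\Spl$ are defined over $\qq$. So are the families $E_R$, $E_C$, $K_{m_r}$ and $J_{\ell_r}$, and so are the open conditions used in the tower. The complex cubic $Y$ served only to choose two integer shifts and to check nonemptiness and dominance. Thus the resulting dominant map $B \times \mathbb{A}^{21} \dashrightarrow \H$ is defined over $\qq$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
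The variety $\H$ is unirational by Theorem \ref{param}, and it dominates $\M_{15}$ by Theorem \ref{schreyer}.
\end{proof}

\begin{rem}
Rescaling any of the six extension classes does not change the resulting object. The construction therefore has $51 + 21 - 6 = 66 = \dim \H$ essential parameters, so a general curve in $\H$ arises from only finitely many configurations in $B^\circ$.
\end{rem}

\end{document}
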